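# Minimal Embeddings with Three Extra Circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every closed connected smooth manifold $M$ of dimension $n\ge5$, we construct a minimal embedding of $M\times\mathbb T^3$ into a round sphere.

**Contents**

1. Minimality and Weights
2. Cores, Necks and Gluing
3. Cores of Arbitrary Topology
4. Cores with Two Directions at Infinity
5. A Pair of Critical Great Spheres
6. Closing the Ends
7. Remaining Problems
8. References

## 1. Minimality and Weights

Let $w$ be a positive smooth function on the unit sphere $S^N\subset\mathbb R^{N+1}$. An immersion $X:M^n\to S^N$ is *$w$-minimal* if it is critical for $\int_M w\,dvol$, that is, if
$$H=\nabla^\perp\log w,$$
where $H$ is the trace of the second fundamental form in $S^N$. For $w=1$ these are the minimal immersions.

Which closed manifolds embed minimally in some round sphere? We show that every manifold does after multiplication by a torus, and that one torus serves all manifolds of all dimensions.

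**1.A. Three Circles Theorem.** *If $M$ is a closed connected smooth manifold of dimension $n\geq5$, then $M\times\mathbb T^3$ admits a smooth minimal embedding into a round sphere.*

**1.B. Corollaries.** (a) *The product $M\times\mathbb T^5$ embeds minimally in a round sphere for every closed connected $M$.*

For $n=3,4$, apply 1.A to $M\times\mathbb T^{5-n}$. For $n\le2$, $M$ itself embeds minimally (see 1.C). Missing circles are supplied by the usual product of minimal submanifolds of spheres.

(b) *For every finitely presented group $G$, the group $G\times\mathbb Z^3$ is the fundamental group of a closed embedded minimal $8$-manifold in a round sphere.*

Indeed, $G$ is the fundamental group of a closed 5-manifold.

**1.C. Remarks on Earlier Work.** (a) No extra factor is needed for surfaces. Orientable ones embed minimally in $S^3$ [L 1970], and nonorientable ones in $S^4$ [KKMS 2026]. In higher dimensions the principal sources of examples are group actions and product constructions; see [T 1966], [HL 1971] and, recently, [W 2026], [Z 2026]. We know of no published construction that applies to an arbitrary $M$.

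(b) Theorem 1.A settles the realization problem up to three circle factors. We do not prove that the torus can be omitted; see section 7.

(c) The passage to weighted spheres in 1.D is the Hsiang–Lawson reduction [HL 1971]. A general version with tensor products is in [Z 2026].

(d) Balancing small catenoids against Green's functions comes from the doubling constructions of Kapouleas and his collaborators; see [KM 2020]. Planar ends are added to Euclidean minimal submanifolds by gluing in [FP 2000], [AP 2001] and [AM 2026]. The positive potential in the proof of 3.C is an instance of the capacity effect of Cioranescu and Murat [CM 1982].

**1.D. Reduction Lemma.** *Divide the coordinates $x_a$ of $\mathbb R^{N+1}$ into "odd" and "even" ones, and let $\iota$ reverse the signs of the odd ones. For each $\alpha=1,2,3$, choose distinct odd primes $p_{\alpha a}$. Put $k_{\alpha a}=p_{\alpha a}$ for odd coordinates and $k_{\alpha a}=2p_{\alpha a}$ for even ones. For $K>0$, let*
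$$Q_\alpha(x)=\sum_a(k_{\alpha a}/K)^2x_a^2,\qquad w=\sqrt{Q_1Q_2Q_3}.$$
*Let $M\subset S^N$ be a closed embedded $w$-minimal submanifold. Suppose that $M\cap\iota M=\emptyset$ and that each point of $M$ has nonzero coordinates of both kinds. Then $M\times\mathbb T^3$ embeds minimally in $S^{8N+7}$.*

*Proof.* Let $e(t)=(\cos t,\sin t)$. For $x\in M$ and $s\in(\mathbb R/2\pi\mathbb Z)^3$, put
$$F(x,s)=\big(x_a\,e(k_{1a}s_1)\otimes e(k_{2a}s_2)\otimes e(k_{3a}s_3)\big)_a.$$
The induced metric is $g_M+K^2\sum Q_\alpha ds_\alpha^2$. Thus the $a$-th component of $\Delta F$ is the same tensor product multiplied by
$$\Delta_Mx_a+\langle\nabla^M\log w,\nabla^Mx_a\rangle-\partial_a\log w.$$
Since $w$ is homogeneous of degree 3, these coefficients form the vector $H-\nabla^\perp\log w-(n+3)x$. Hence $\Delta F=-(n+3)F$, and $F$ is minimal.

If $F(x,s)=F(x',s')$, then $k_{\alpha a}(s_\alpha-s'_\alpha)\in\pi\mathbb Z$ whenever $x_a\ne0$. Two of these integers are coprime, so $s-s'\in\pi\mathbb Z^3$. A shift of one $s_\alpha$ by $\pi$ acts as $\iota$. Therefore the number of shifts is even and $x=x'$. So $F$ embeds the product of $M$ with the quotient of the torus by the even shifts, and this quotient is again a 3-torus. QED.

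*Plan.* We first realize $M$, punctured finitely many times, as a minimal submanifold of $\mathbb R^{2n+1}$ with planar ends (section 3). We then make every end parallel to one of two given planes (section 4). Finally, we shrink this submanifold and close each end by a great sphere, which the weight $w$ holds in the required position (sections 5 and 6).

Throughout, $n\ge5$. We write $A$ for the second fundamental form and
$$L\varphi=\Delta^\perp\varphi+\sum\langle A_{ij},\varphi\rangle A_{ij}$$
for the Euclidean Jacobi operator. Constants implied by $\lesssim$ and $\asymp$ do not depend on the small parameter under discussion.

## 2. Cores, Necks and Gluing

An end is *planar* if it is the graph of a function $u$ with $\nabla^ku=O(r^{2-n-k})$ over the complement of a ball in an affine $n$-plane, its *end plane*.

A *core of type $M$* is a connected minimal immersion $X:\Sigma^n\to\mathbb R^{2n+1}$ consisting of a compact part and $J\ge2$ planar ends, whose compactification by inversion of the ends is diffeomorphic to $M$. Let $h_j$ be the bounded harmonic function on $\Sigma$ with limit 1 at the $j$-th end and limit 0 at the others.

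A core is *rigid* if it has no nonzero Jacobi field tending to zero at infinity. It is *separated* if $(X,h_1,\dots,h_J)$ is injective. It is *good* if it is rigid and separated.

*Weighted spaces.* Given a positive scale function $r$, let $\mathcal C^k_\mu$ consist of the normal fields whose scale-invariant $C^{k,1/2}$-norms at scale $r$ are $O(r^{-\mu})$. We use the following standard facts (see [LM 1985] and [LP 1987, §9]).

On a submanifold with planar ends, $L:\mathcal C^2_{1/2}\to\mathcal C^0_{5/2}$ is Fredholm of index zero. A Jacobi field that decays along an end is $O(r^{2-n})$ there, with corresponding bounds on derivatives. Far out on an end, $r^{-1/2}$ is a barrier for $\Delta$ and for $\Delta+|A|^2$.

We also use that the normal part of $H(X+\varphi)$ equals
$$H+L\varphi+O\big(|\nabla\varphi||\nabla^2\varphi|+|A||\nabla\varphi|^2\big),\tag{1}$$
with the corresponding Hölder and difference estimates. In the remainder, $\varphi$ is differentiated as a vector-valued function.

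**2.A. Moving the Planes.** *Regard a good core as lying in $\mathbb R^N\supset\mathbb R^{2n+1}$. Every small displacement of its end planes in $\mathbb R^N$ is realized by a nearby rigid and separated minimal immersion with planar ends, depending smoothly on the planes. The derivative with respect to translation of the $j$-th plane by $e\perp\mathbb R^{2n+1}$ is $h_je$.*

*Proof.* In the added directions $L=\Delta$, so rigidity persists in $\mathbb R^N$. Move the ends by rigid motions, cut off in a compact region, and apply the implicit function theorem. Iteration of the equation $\Delta u=O(|\nabla u|^2|\nabla^2u|)$ improves the decay $r^{-1/2}$ to $r^{2-n}$. The stated derivative is harmonic and has the stated limits.

Suppose that a sequence of perturbations tending to zero has pairs of distinct points with equal values of $(X,h)$. By the barriers, the functions $h_j$ converge uniformly. They lie strictly between 0 and 1 at finite points, while $h$ tends to the $j$-th basis vector at the $j$-th end. After passing to a subsequence, both points therefore tend to the same finite point or to the same end. The first is impossible because of $C^1$-convergence to an immersion, and the second because the ends are graphs. QED.

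*Necks.* Write $\mathbb R^{2n+1}=\mathbb R^n_x\times\mathbb R_z\times\mathbb R^n_y$, and let $\nu=\partial_z$. Let $C\subset\{y=0\}$ be the catenoid with *lower* end plane $z=0$ and *upper* end plane $z=1$.

Its decaying Jacobi fields are the normal parts of the translations along $\mathbb R^n_x$. To see this, note that their $y$-components are harmonic and hence zero, and separate variables in the remaining component:

- In degree 0, the solutions come from vertical translation and dilation, and no nonzero combination decays at both ends.
- In degree 1, they come from horizontal translations and from rotations, and the latter grow.
- Higher degrees are excluded by Sturm comparison with the positive solution in degree 1.

These decaying fields are odd under the involution $(x,z,y)\mapsto(-x,z,-y)$. The implicit function theorem for invariant submanifolds thus gives, for all small $n\times n$ matrices $B$, a smooth family of embedded cores $C_B$ of type $S^n$ with end planes
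$$\{(x,0,0)\},\qquad\{(x,1,Bx)\}.$$
By the symmetry, the lower end is the graph of $\kappa r^{2-n}\nu+O(r^{1-n})$, where $\kappa=\kappa(B)>0$. Put $m=(n-2)|S^{n-1}|\kappa$.

**2.B. Neck Lemma.** *If $B$ is small and invertible, then $C_B$ is good. A Jacobi field $\varphi$ which decays on the upper end and tends to a vector $a$ on the lower end satisfies, on the lower end,*
$$\int_{|x|=K}\partial_r\varphi=(n-1)m\langle a,\nu\rangle\nu+O(|a|/K).\tag{2}$$

*Proof.* The two end planes have a unique common perpendicular. Hence every infinitesimal displacement of this pair is produced by a similarity together with a variation of $B$. In particular, for every Killing field $V$ there is a Jacobi field $\psi$ such that $\psi$ decays on the lower end and $\psi-V^\perp$ decays on the upper end.

The Wronskian $\mathcal W(\varphi,\psi)=\int(\langle\varphi,\partial\psi\rangle-\langle\psi,\partial\varphi\rangle)$ of two Jacobi fields, where $\partial$ is the conormal derivative, is the same on all cross-sections. If $\varphi$ decays on both ends, evaluation at the two ends gives $\mathcal W(\varphi,\psi)=0$ and $\mathcal W(\varphi,\psi-V^\perp)=0$. So $\mathcal W(\varphi,V^\perp)=0$.

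Suppose that such fields $\varphi\ne0$ exist for a sequence of invertible $B\to0$. By the Fredholm property, after normalization they subconverge to the field of a horizontal translation $e\neq0$ of $C$. Its Wronskian with the rotation in the $(e,\nu)$-plane is nonzero, because these are independent solutions of the same second order ODE. This contradiction proves rigidity. Separation follows from embeddedness.

By rigidity, $\varphi$ in (2) is determined by $a$. Translations along the upper plane give all limits $a\in\mathbb R^n_y$, and have no $r^{2-n}$ term. Dilation about the point $\nu$ gives
$$-\nu+(n-1)\kappa r^{2-n}\nu+O(r^{1-n}).$$
Formula (2) follows. QED.

**2.C. Gluing Lemma.** *Let $\Sigma$ and $\Sigma'$ be good cores of types $M$ and $S^n$. Suppose that an end of $\Sigma$ is parallel to the tangent plane of $\Sigma'$ at a point $z$. Then there are good cores of type $M$ whose ends are parallel to the other ends of $\Sigma$ and to the ends of $\Sigma'$, and which approximate $\Sigma$ arbitrarily well on compact sets.*

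*Proof.* Translate the two cores so that $z$ is the origin and the end plane in question is $T_z\Sigma'$. At radius $\rho=t^{(n-1)/n}$, both $t\Sigma$ and $\Sigma'$ are graphs of height $O(\rho^2)$ over this plane. Interpolate between them there. The resulting mean curvature is $O(1)$ and is supported where $r\asymp\rho$. Here $r$ is comparable to $t$ plus the intrinsic distance from the compact part of $t\Sigma$.

The operator $L:\mathcal C^2_{1/2}\to\mathcal C^0_{5/2}$ is uniformly invertible as $t\to0$. Otherwise, take fields with $\sup r^{1/2}|\varphi|=1$ and $L\varphi\to0$, and rescale at points where the supremum is nearly attained. The limit is a nonzero field of size $O(r^{-1/2})$ of one of three kinds:

- a Jacobi field on $\Sigma$;
- a Jacobi field on $\Sigma'\setminus\{z\}$, whose singularity is removable;
- a harmonic function on $\mathbb R^n\setminus\{0\}$.

Rigidity excludes the first two. The third is excluded because $0<1/2<n-2$.

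The error has norm $O(\rho^{5/2})$, and the quadratic term in (1) has norm $O(t^{-3/2}\|\varphi\|^2)$. Since $\rho^{5/2}t^{-3/2}\to0$, the contraction principle gives a rigid core of type $M\#S^n=M$. Its dilation by $1/t$ converges to $\Sigma$ on compact sets.

It remains to check separation. The new harmonic functions subconverge to bounded harmonic functions on $\Sigma$ and, after removing the singularity, on $\Sigma'$. Barriers fix their limits at the unglued ends. The barrier $(t/r)^{1/2}$ on the joining annulus shows that the limit at the glued end of $\Sigma$ equals the value at $z$. Consequently, on each of the two pieces we recover its own functions $h_j$, the function of the glued end being the sum over the ends of $\Sigma'$.

Now argue as in 2.A. Two points with equal $(X,h)$ must both escape through the glued end of $\Sigma$. The same argument on $\Sigma'$ shows that both tend to $z$. But the joining annulus is a graph. QED.

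## 3. Cores of Arbitrary Topology

**3.A. Existence Proposition.** *Every closed connected $n$-manifold $M$ is the type of a good core.*

Embed $M$ in $S^{2n}\subset\mathbb R^{2n+1}$ by Whitney's theorem. Its Euclidean mean curvature $H_M$ vanishes nowhere. We shall balance $H_M$ by many small copies of one good neck $C_B$. Their spacing is $d\to0$ and their size is $\varepsilon$, where
$$\varepsilon^{n-1}=d^n.$$
Thus $d^{3/2}\ll\varepsilon\ll d\ll\sqrt\varepsilon$.

**3.B. The Approximate Solution.** Take a maximal $d$-separated set $\{o_k\}\subset M$ and a partition of unity $\chi_k$, with scale-invariant bounds, such that $\chi_k$ is supported in $B(o_k,2d)$ and equals 1 on $B(o_k,d/4)$. In the latter ball choose $n+1$ points $p_j$ at mutual distances $\asymp d$.

Use normal coordinates at $o_k$, and trivialize the normal bundle by radial parallel transport. Write
$$-\int\chi_kH_M\,dx=\sum_jm\,\varepsilon_j^{n-1}\nu_j,$$
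where the sum is over these $n+1$ points and the $\nu_j$ form an orthonormal normal basis making equal acute angles with the left side. Then $\varepsilon_j\asymp\varepsilon$. Let $v_k$ be the decaying solution of the Euclidean equation
$$\Delta v_k=-\chi_kH_M-\sum_jm\,\varepsilon_j^{n-1}\nu_j\delta_{p_j}.$$
The right side has total mass zero, so $|\nabla^iv_k|\lesssim d^{n+1}|x|^{1-n-i}$ for $|x|\ge3d$. Cut off $v_k$ at radius $\sqrt d$ and let $v=\sum v_k$.

Let $r$ be the distance to the nearest $p_j$, and put
$$R=(d/r)^n=\varepsilon^{-1}(\varepsilon/r)^n.$$
The centres $o_k$ at distance $\asymp s\gg d$ from a point contribute $O(ds^{1-i})$ to $\nabla^iv$ there. Summing dyadically, near $p_j$ we get
$$v=\kappa\varepsilon_j^{n-1}|x-p_j|^{2-n}\nu_j+v^{reg},$$
$$|v^{reg}|\lesssim d^{3/2},\qquad|\nabla v^{reg}|\lesssim d|\log d|,\qquad|\nabla^iv^{reg}|\lesssim d^{2-i}\quad(i\ge2).$$
In our trivializations, $\Delta^\perp-\Delta=O(|x|^2)\nabla^2+O(|x|)\nabla+O(1)$. Together with the cutoff errors, this gives $\Delta^\perp v+H_M=O(\sqrt d\,R)$.

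Put $\rho=\sqrt{\varepsilon d}$. Over $\{r\ge\rho\}$, the graph of $v$ has mean curvature
$$H_M+\Delta^\perp v+O\big((|v|+|\nabla v|)(1+|\nabla^2v|)\big)=O(d^cR)$$
for some $c=c(n)\in(0,1)$.

At $p_j+v^{reg}(p_j)$ place a copy of $\varepsilon_jC_B$ with axis $\nu_j$ and lower plane parallel to $T_{p_j}M$. Where $r\asymp\rho$, the neck and the graph of $v$ have the same leading term over this plane. The relative errors are $O(\varepsilon/\rho)$, $O((\rho/d)^{n-1}|\log d|)$ and $O(d)$. Interpolate between them.

We obtain a submanifold $\Sigma_d$ of type $M$ with planar ends. On the necks, let $r$ be comparable to $\varepsilon$ plus the distance from the waist. After decreasing $c$, we have everywhere
$$|H|\lesssim d^cR,\qquad|\nabla^iA|\lesssim Rr^{-i}.\tag{3}$$
These and subsequent pointwise bounds include the Hölder seminorms at scale $r$.

Fix a large $K_0$. The *upper ends* $U_j$ are the parts $r\ge K_0\varepsilon$ of the upper halves of the necks; on them $H=0$. The rest is the *body*. Define three weights:

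| | $g_0$ | $g_1$ | $\omega$ |
|---|---|---|---|
| body | $\varepsilon$ | $\sqrt\varepsilon+(\varepsilon/r)^{n-1}$ | $1+\varepsilon^{-1}(\varepsilon/r)^{n+c}$ |
| upper ends | $\varepsilon(\varepsilon/r)^{1/2}$ | $(\varepsilon/r)^{3/2}$ | $\varepsilon^{-1}(\varepsilon/r)^{5/2}$ |

With the same Hölder convention, put
$$\|\varphi\|=\sup\frac{|\varphi|}{g_0}+\sup\frac{|\nabla\varphi|+r|\nabla^2\varphi|}{g_1},\qquad\|f\|_*=\sup\frac{|f|}\omega.$$
By (3), $\|H\|_*\lesssim d^c(d/\varepsilon)^c\to0$.

**3.C. Uniform Estimate.** *For small $d$, we have $\|\varphi\|\lesssim\|L\varphi\|_*$.*

*Proof. Step 1.* We show that $\|\varphi\|\lesssim1$ if $|\varphi|\le g_0$ and $\|L\varphi\|_*\le1$.

Schauder estimates give $|\nabla^i\varphi|\lesssim g_0r^{-i}$ for $i\le2$. This suffices on the upper ends and wherever $r\lesssim\varepsilon$.

The part $r\ge K_0\varepsilon$ of the body is a normal graph over a domain of $M$, with height $O(\varepsilon)$, gradient $O(g_1)$ and Hessian $O(R)$. Regard $\varphi$ as a vector-valued function on this domain. The Schauder bounds and (3) give
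$$|\Delta_M\varphi|\lesssim|L\varphi|+R\varepsilon/r\lesssim\omega.\tag{4}$$
Cut off $\varphi$ at $r\asymp\varepsilon$ to obtain a function $\tilde\varphi$ on $M$ with $|\tilde\varphi|\le\varepsilon$ and $|\Delta_M\tilde\varphi|\lesssim\min(\omega,1/\varepsilon)$. The latter weight has integral $O(d^n)$ over each Voronoi cell of the set $\{p_j\}$. Green's formula on a ball of radius $\sqrt\varepsilon$ gives
$$|\nabla\tilde\varphi(x)|\lesssim\sqrt\varepsilon+\int_{B(x,\sqrt\varepsilon)}\frac{|\Delta_M\tilde\varphi(y)|}{dist(x,y)^{n-1}}\,dy\lesssim\sqrt\varepsilon+(\varepsilon/r)^{n-1}.$$
The last term comes from the nearest neck, and all other cells together contribute $O(\sqrt\varepsilon)$. Since $r\omega\lesssim g_1$, Schauder estimates for $\varphi$ minus a constant bound the Hessian as required.

*Step 2.* If the assertion fails, there is a sequence $d\to0$ with $\sup|\varphi|/g_0=1$ and $\|L\varphi\|_*\to0$. Let $a_j$ be the value of $\varphi/\varepsilon$ at a point of the cell of $p_j$ where $r\asymp d$. Integrating the gradient bound gives
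$$|\varphi/\varepsilon-a_j|\lesssim\frac d{\sqrt\varepsilon}+\Big(\frac\varepsilon r\Big)^{n-2}\ \text{ on this cell},\qquad|a_i-a_j|\lesssim\frac{dist(p_i,p_j)}{\sqrt\varepsilon}.\tag{5}$$

Along any sequence of necks, rescaled to $C_B$, the fields $\varphi/\varepsilon$ subconverge to a Jacobi field which decays on the upper end and tends to $\lim a_j$ on the lower end. Thus (2) computes the flux through $r=K\varepsilon$, uniformly in $j$. By (4), the integral of $|\Delta_M\varphi|$ over the rest of the cell is $d^n(o(1)+O(1/K))$. Letting first $d\to0$ and then $K\to\infty$, we obtain
$$\int_{\text{cell of }p_j}\Delta_M\tilde\varphi=(n-1)m\,\varepsilon\,\varepsilon_j^{n-2}\langle a_j,\nu_j\rangle\nu_j+o(d^n),\tag{6}$$
uniformly in $j$.

Now dilate $M$ by $1/\sqrt\varepsilon$ about a point $p_j$ where $|a_j|$ is largest. The cells shrink to points. By (5), $\tilde\varphi/\varepsilon$ subconverges in $L^1_{loc}$ to a bounded Lipschitz function $\psi$ on $\mathbb R^n$, with values in the limiting normal space, and $|\psi(0)|=\lim\max|a_j|$. By (6),
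$$\Delta\psi=\mathcal V\psi$$
for a bounded measurable symmetric matrix $\mathcal V$.

We have $\varepsilon\varepsilon_j^{n-2}\asymp d^n$, and the $\nu_j$ at each $o_k$ form an orthonormal basis. Hence $\mathcal V\ge c_0>0$ on the normal space. So $\Delta|\psi|^2\ge2c_0|\psi|^2$, and the bounded function $\psi$ vanishes.

Therefore $\max|a_j|\to0$. By rigidity of $C_B$, all the limits on necks vanish. Then (5) gives $\varphi/\varepsilon\to0$ uniformly on the body, and the barrier gives $|\varphi|/g_0\to0$ on the upper ends. This contradicts the normalization. QED.

*Proof of 3.A.* The operator $L$ has index zero, so 3.C makes it uniformly invertible. Since $|A|\lesssim1/r$ and $g_1^2/r\lesssim\omega$, the remainder in (1) has $\|\cdot\|_*$-norm $O(\|\varphi\|^2)$. The contraction principle gives a core of type $M$, with $\|\varphi\|\to0$. Its linearized equation is a small perturbation of $L$, so it is rigid.

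To prove separation, consider the positive harmonic function $1-h_j$ and the sphere $\Gamma_j=\{r=2K_0\varepsilon\}\subset U_j$. On the side of $\Gamma_j$ containing the body, $1-h_j\ge\min_{\Gamma_j}(1-h_j)$. On the other side, Harnack's inequality and the barrier give
$$1-h_j\lesssim(\varepsilon/r)^{1/2}\min_{\Gamma_j}(1-h_j).$$
So there is a $K$, independent of $d$, such that $h_j$ separates $U_j\cap\{r\ge K\varepsilon\}$ from the complement of $U_j$.

Each $U_j$ is a graph. Also, because $M$ and $C_B$ are embedded, the union of the body with all the sets $U_j\cap\{r\le K\varepsilon\}$ is embedded for small $d$. These cases cover all pairs of points. QED.

## 4. Cores with Two Directions at Infinity

Call a pair $P,P'$ of linear $n$-planes in $\mathbb R^{2n+1}$ *admissible* if they are the end directions of a good neck on which $A(v,\cdot)$ is injective for some tangent vector $v$.

**4.A. Two Directions Proposition.** *If $P,P'$ is admissible, then every closed connected $n$-manifold is the type of a good core with each end parallel to $P$ or $P'$.*

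*Proof.* Consider all good cores of type $S^n$ with ends parallel to $P$ or $P'$. Let $\mathcal U$ be the closure, in the Grassmannian, of the set of their tangent planes.

Suppose that a good core has all its end directions in $\mathcal U$. By 2.A we may perturb these directions to actual tangent planes of such spherical cores. We then apply 2.C to the ends one after another. The result has the same type, has only the directions $P,P'$ at infinity, and approximates the original core on any given compact set.

By 3.A, it is therefore enough to show that $\mathcal U$ is the whole Grassmannian. The same procedure also shows:

$(*)$ *If the end directions of a good neck belong to $\mathcal U$, then so do all its tangent planes.*

Let $S_t$ be a smooth curve in $\mathcal U$ whose derivative $D\in Hom(S,S^\perp)$ at $S=S_0$ is injective. Let $\nu(D)\in S^\perp$ be a unit normal to the image of $D$. By 2.B there are good necks with end directions $S$ and $S_t$. As $t\to0$, they converge to a catenoid in $S\oplus\mathbb R\nu(D)$. The tangent planes of a catenoid are dense among the hyperplanes of its span. So $(*)$ gives:

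$(**)$ *Every $n$-plane in $S\oplus\mathbb R\nu(D)$ belongs to $\mathcal U$.*

Among the submanifolds of the Grassmannian which lie in $\mathcal U$ and have an injective tangent vector, choose one, $\mathcal Z$, of maximal dimension. Such submanifolds exist by admissibility, since $A(v,\cdot)$ is the derivative of the Gauss map.

Let $D\in T_S\mathcal Z$ be injective, and extend it to a local vector field on $\mathcal Z$. By $(**)$, the map
$$(S',\lambda)\mapsto\text{graph of }\lambda\otimes\nu(D_{S'}),\qquad S'\in\mathcal Z,\quad\lambda\in(S')^*,$$
takes values in $\mathcal U$. The image of its differential at $(S,0)$ is $T_S\mathcal Z+Hom(S,\mathbb R\nu(D))$. This image is the tangent space of a submanifold lying in $\mathcal U$, so maximality gives
$$Hom(S,\mathbb R\nu(D))\subset T_S\mathcal Z.$$
We may now apply the same conclusion to all the injective tangent vectors $D+\lambda\otimes\nu(D)$. Their normals span $S^\perp$. Hence $T_S\mathcal Z=Hom(S,S^\perp)$, and $\mathcal U$ has an interior point.

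If $S$ is an interior point, $(**)$ applies to every normal direction, at $S$ and at all nearby planes. So every plane meeting $S$ in dimension $n-1$ is interior as well. Any two planes are joined by at most $n$ such steps. QED.

## 5. A Pair of Critical Great Spheres

For a quadratic form $S$ on $\mathbb R^{n+1}$, put
$$\beta(S)=(\operatorname{tr}S)^2+2\operatorname{tr}(S^2).$$
The averages of $S(x)$ and $S(x)^2$ over $S^n$ are $\operatorname{tr}S/(n+1)$ and $\beta(S)/((n+1)(n+3))$.

Let $e_i,f_i$, with $i\in\mathbb Z/(n+1)$, be an orthonormal basis of $\mathbb R^{2n+2}$. For small $\theta>0$, define
$$E=span\{\cos\theta\,e_i+\sin\theta\,f_i\},\qquad E'=span\{\cos\theta\,e_i+\sin\theta\,f_{i+1}\}.$$
For either space, denote the displayed basis by $\ell_i$, and put $\hat\ell_i=\partial_\theta\ell_i$. The $\hat\ell_i$ form an orthonormal basis of the orthogonal complement. The unit vector $p=(n+1)^{-1/2}\sum\ell_i$ is the same for both spaces.

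**5.A. Admissibility Lemma.** *For small $\theta$, the planes $P=E\cap p^\perp$ and $P'=E'\cap p^\perp$ form an admissible pair in $p^\perp=\mathbb R^{2n+1}$.*

*Proof.* The map $\sum x_ie_i\mapsto\sum x_i(f_{i+1}-f_i)$ is injective on $\{\sum x_i=0\}$. So, in suitable orthonormal frames, $P$ and $P'$ are the end directions of $C_B$ with $B=\theta B_0+O(\theta^2)$ and $B_0$ invertible. This neck is good by 2.B.

Write the catenoid as $(\rho(s)\sigma,z(s))$, with $\sigma\in S^{n-1}$. The first variation of $C_B$ in $\theta$ is the harmonic function $y=h(s)B_0\sigma$, where $h$ grows on the upper end and decays on the lower end. Thus $h$ and $\rho$ are independent solutions of one second order ODE, and $(h/\rho)'\ne0$.

At a point of the waist, $A(\partial_s,\partial_s)$ has a component of order 1 along the normal of the catenoid in $\{y=0\}$, and its $y$-component is $O(\theta)$. For $v$ tangent to $S^{n-1}$, the vector $A(\partial_s,v)$ is $O(\theta)$, with $y$-component $\theta\rho(h/\rho)'B_0v+O(\theta^2)$. Hence $A(\partial_s,\cdot)$ is injective. QED.

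Let $c,q$ be quadratic forms on $\mathbb R^{2n+2}$, diagonal in the basis $e_i,f_i$. For $(n+1)$-dimensional subspaces $F$, put
$$\Phi(F)=\operatorname{tr}(q|F)-\beta(c|F).$$
For each of $E$ and $E'$, let
$$\Lambda_i=\sum_kc(\ell_k)+2c(\ell_i),\qquad\gamma_i=c(\ell_i,\hat\ell_i).$$
When necessary, a prime marks the quantities belonging to $E'$.

**5.B. Critical Pair Lemma.** *For small $\theta>0$, there are $c,q$ such that $E$ and $E'$ are nondegenerate critical points of $\Phi$, all $\gamma_i,\gamma_i'$ are nonzero, and the $2n+2$ numbers $\Lambda_i,\Lambda_i'$ are distinct.*

*Proof.* Parametrize the subspaces near either space as the spans of the vectors $\ell_i+\sum_kZ_{ki}\hat\ell_k$. In the orthonormalized basis, the first variation of $c|F$ is
$$\dot S(Z)_{ik}=\gamma_kZ_{ki}+\gamma_iZ_{ik}.$$
The space is critical if $q-2\Lambda_ic$ is scalar on $span(\ell_i,\hat\ell_i)$ for each $i$. In that case the quadratic part of $\Phi$ is
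$$\sum D_{ki}Z_{ki}^2-\beta(\dot S(Z)),\qquad D_{ki}=(q-2\Lambda_ic)(\hat\ell_k)-(q-2\Lambda_ic)(\ell_i),\tag{7}$$
and $D_{ii}=0$.

Put $\tau=\sin^2\theta$ and $a_i=c(e_i)$. For $0\le i\le n$, set
$$c(f_i)=b_i=2^i,\qquad q(f_i)=2b_i^2-2Tb_i,$$
where $T$ is large. Eliminating $q(e_i)$ from the two criticality conditions leaves
$$q(f_{i+1})-q(f_i)=2\Lambda_i(a_i-b_i)-2\Lambda_i'(a_i-b_{i+1}).$$
Here $\Lambda_i'-\Lambda_i=2\tau(b_{i+1}-b_i)$. At $\tau=0$, the system becomes
$$\sum_ka_k+2a_i=b_i+b_{i+1}-T.$$
This linear system is invertible, and its solution has all $a_i<0$ if $T$ is large. The implicit function theorem solves the system for small $\tau$. The cyclic sums $b_i+b_{i+1}$ are distinct, which gives the assertion about $\Lambda_i,\Lambda'_i$. Since $a_i\ne b_k$ for all $i,k$, the numbers $\gamma_i,\gamma_i'$ are nonzero.

Consider (7) at $E$. It is negative definite in the diagonal entries of $Z$. The other entries split into pairs, with the forms
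$$D_{ki}Z_{ki}^2+D_{ik}Z_{ik}^2-4(\gamma_kZ_{ki}+\gamma_iZ_{ik})^2.$$
We have $\gamma_k^2=\tau(1-\tau)(a_k-b_k)^2$ and
$$D_{ki}=2(b_k-b_i)(b_k-b_{i+1})+O(\tau).$$
So only the pairs with $k=i+1$ need attention. For these, the criticality conditions give
$$D_{ki}=2(\Lambda_i'-\Lambda_i)(b_k-a_i)+2\tau(\Lambda_k-\Lambda_i)(a_k-b_k).$$
Using $\Lambda_k-\Lambda_i=2(a_k-a_i)+O(\tau)$, we find
$$D_{ki}-4\gamma_k^2=4\tau(b_k-a_i)(a_k-b_i)+O(\tau^2).$$
The coefficient of $Z_{ik}^2$ has a nonzero limit, and the mixed coefficient is $O(\tau)$. The determinant is therefore a nonzero multiple of $\tau$, up to $O(\tau^2)$.

The calculation at $E'$ is the same, with $k=i-1$ and leading term $4\tau(b_i-a_i)(a_{i-1}-b_{i+1})$. QED.

## 6. Closing the Ends

Fix $\theta,c,q$ as in section 5. By 4.A, there is a good core $\Sigma\to p^\perp$ of type $M$ with end planes
$$t_j+(E_j\cap p^\perp),\qquad E_j\in\{E,E'\},\quad t_j\perp E_j,\quad j=1,\dots,J.$$

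**6.A. The Weight.** For each pair $b=(j,i)$, use the data $\Lambda_i,\gamma_i,\hat\ell_i$ of $E_j$ to define
$$\Lambda_b=\Lambda_i,\qquad\sigma_b=2\gamma_i\sqrt{n+1}\,\langle t_j,\hat\ell_i\rangle,\qquad\lambda_b=\frac32\Big(\sum_k|\sigma_{jk}|+2|\sigma_{ji}|\Big).$$
By 2.A we may translate the end planes slightly so that all $\sigma_b\ne0$ and $\lambda_{ji}\ne\lambda_{j'i}$ for $j\ne j'$. Put $\xi_b=-\frac14\operatorname{sign}\sigma_b$.

Add to $\mathbb R^{2n+2}$ one coordinate $y_b$, with basis vector $g_b$, for each $b$. Call the resulting space $\mathbb R^{N+1}$. The core is now fixed, and $\varepsilon\to0$ is a new parameter. Let
$$\delta=\varepsilon^{5/4},\qquad\eta=\sqrt{\delta\varepsilon}=\varepsilon^{9/8},$$
and define the diagonal forms
$$u_1=\delta c+\sum\xi_by_b^2,\qquad u_2=\frac14\sum y_b^2,$$
$$(n+3)u_3=\delta^2q+\delta\sum(2\xi_b\Lambda_b+\varepsilon\lambda_b)y_b^2.$$
On $S^N$, set
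$$Q_1=1+u_1+u_2,\qquad Q_2=1-u_1+u_2,\qquad Q_3=1-2u_2+u_3.$$
These are restrictions of positive diagonal quadratic forms.

Declare the $e_i$-coordinates odd and all others even. The ratio of consecutive primes tends to 1, so by taking $K$ large we can put the $Q_\alpha$ in the form required in 1.D while changing their coefficients by $O(\varepsilon^{10})$. We do so; this change is absorbed in all the errors below.

Let $w=\sqrt{Q_1Q_2Q_3}$. Where $|y|\lesssim\eta$, we have $u_1=O(\delta)$, $u_2=O(\delta\varepsilon)$ and $u_3=O(\delta^2)$. Multiplying out, we find there
$$2w=2+u_3-u_1^2-3u_2^2+\mathcal R,\qquad|\nabla\mathcal R|\lesssim\delta^2\eta,\quad|\nabla w|\lesssim\delta\eta,\quad|\nabla^2w|\lesssim\delta.\tag{8}$$

**6.B. Weighted Areas of Great Spheres.** For a subspace $F$ with unit sphere $S(F)$, let $W(F)=\int_{S(F)}w$. Fix $j$, and parametrize subspaces near $E_j$ by
$$F=span\Big\{\ell_i+\varepsilon\sum_kZ_{ki}\hat\ell_k+\eta\sum_bY_{bi}g_b\Big\}.$$
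Write $Y_b=(Y_{bi})_i\in\mathbb R^{n+1}$. By (8), a fixed positive multiple of $W$ equals
$$const+(n+3)\operatorname{tr}(u_3|F)-\beta(u_1|F)-3\beta(u_2|F),$$
up to a term whose differential on the Grassmannian is $O(\delta^2\eta)$.

Divide by $\delta^2\varepsilon^2$ and use (7) and $\eta^2=\delta\varepsilon$. Up to a constant, the result is
$$\frac2\varepsilon\sum_{b,i}\xi_b(\Lambda_b-\Lambda_i)Y_{bi}^2+\Psi(Z,Y)+o(1)\tag{9}$$
in $C^1$ on bounded sets, where
$$\Psi=\sum D_{ki}Z_{ki}^2-\beta\Big(\dot S(Z)+\sum\xi_bY_bY_b^T\Big)+\sum\lambda_b|Y_b|^2-3\beta\Big(\frac14\sum Y_bY_b^T\Big).$$
Notice that any covector of size $O(\delta^2\eta)$ on the Grassmannian becomes $O(\eta/\varepsilon)=o(1)$ in this normalization.

Call an entry $Y_{bi}$ *resonant* if $\Lambda_b=\Lambda_i$. By 5.B, this means that $b=(j',i)$ with $E_{j'}=E_j$. Take the gradient of (9) and multiply its nonresonant components by $\varepsilon$. The resulting maps converge locally uniformly to a map $G_j$. The nonresonant components of $G_j$ are $4\xi_b(\Lambda_b-\Lambda_i)Y_{bi}$, and its other components are partial derivatives of $\Psi$.

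**6.C. Positioning Lemma.** *The map $G_j$ has a nondegenerate zero $(Z^*,Y^*)$ whose only nonzero entries are*
$$Z^*_{ii}=\sqrt{n+1}\,\langle t_j,\hat\ell_i\rangle,\qquad Y^*_{(j,i),i}=2\sqrt{|\sigma_{ji}|}.$$

*Proof.* The derivative of $G_j$ is block triangular, with an invertible nonresonant block. So we may set the nonresonant entries equal to zero and study $\Psi$. Each $Y_bY_b^T$ is then diagonal. The off-diagonal entries of $Z$ decouple, and they are nondegenerate by 5.B.

First set also $Y_{(j',i),i}=0$ for $j'\ne j$. Near our point, use the coordinates
$$s_i=2\gamma_iZ_{ii}+\xi_{ji}Y_{(j,i),i}^2,\qquad z_i=\tfrac14Y_{(j,i),i}^2.$$
The remaining part of $\Psi$ is
$$-\beta(\operatorname{diag}s)+4\sum_i\lambda_{ji}z_i-3\beta(\operatorname{diag}z).$$
By the definition of $\lambda_{ji}$, it has a nondegenerate maximum at $s_i=0$, $z_i=|\sigma_{ji}|$. This is the stated point.

Each of the other resonant variables enters the quadratic part of $\Psi$ there only through $(\lambda_{j'i}-\lambda_{ji})Y_{(j',i),i}^2$. These coefficients are nonzero. QED.

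**6.D. Solving Modulo Rotations of the Spheres.** For each $j$, let $F_j$ have parameters in a fixed small closed ball about the zero in 6.C. Use the central projection
$$x\mapsto\frac{p+\varepsilon x}{|p+\varepsilon x|}$$
from $p^\perp=\mathbb R^N$ to $S^N$. The sphere $S(F_j)$ corresponds to an affine plane through $Zp+(\eta/\varepsilon)Yp$, with slope $\varepsilon Z+\eta Y$ over $E_j\cap p^\perp$. Since $Z^*p=t_j$, this plane is close to the $j$-th end plane of $\Sigma$.

By 2.A, a perturbation of $\Sigma$ has exactly these end planes. Project it to $S^N$. At a fixed distance from $p$, cut off the deviation of each end from $S(F_j)$, and continue by the rest of $S(F_j)$. This gives an immersion of the closed manifold $M$, on which $|y|\lesssim\eta$.

Let $r$ be comparable to $\varepsilon+dist(\cdot,p)$. Central projection preserves unparametrized geodesics and distorts the rescaled metric by $O(r^2)$. Hence
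$$|H|\lesssim\varepsilon^{n-1}r^{2-n},$$
and this includes the cutoff error. Together with (8), this gives
$$\|H-\nabla^\perp\log w\|_{\mathcal C^0_{5/2}}\lesssim\varepsilon^{7/2}+\delta\eta\lesssim\delta\eta.$$

Let $\mathcal K_j=Hom(F_j,F_j^\perp)$. Viewed as normal fields, its elements form the kernel of the Jacobi operator $\Delta+n$ of $S(F_j)$. Choose a bump function $\chi_j\ge0$ on this sphere, of fixed size and supported near $-p$. We seek a normal graph $\varphi$ and elements $k_j\in\mathcal K_j$ such that
$$H-\nabla^\perp\log w=\sum_j\chi_jk_j^\perp,\qquad\int\chi_j\langle\varphi,k\rangle=0\quad\text{for all }j\text{ and }k\in\mathcal K_j.\tag{10}$$
Here $k_j^\perp$ is the projection to the normal space of the graph.

The linearized system has index zero. It is uniformly invertible, with $\varphi\in\mathcal C^2_{1/2}$, by the argument in 2.C. Indeed, the terms containing $w$ tend to zero, and the limits on the core and on $\mathbb R^n\setminus\{0\}$ vanish as before. A limit on the $j$-th sphere extends across $p$ and satisfies $(\Delta+n)\varphi=\chi_jk_j$. Pairing with $k_j$ gives $k_j=0$, and the orthogonality condition then gives $\varphi=0$.

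Since $\varepsilon^{-3/2}\delta\eta\to0$, the contraction principle solves (10). The solution depends continuously on the $F_j$, and
$$|\varphi|+r|\nabla\varphi|\lesssim\delta\eta\,r^{-1/2}=o(\eta).\tag{11}$$

**6.E. Removing the Obstruction.** Let $\mathcal D_j$ be the disc in the solution consisting of the $j$-th end beyond $r=K_0\varepsilon$ and its spherical continuation, where $K_0$ is large and fixed. Extend $V\in\mathcal K_j$ to a skew-symmetric matrix, hence to a Killing field of $S^N$. The boundary of $\mathcal D_j$ has area $O(\varepsilon^{n-1})$. For $|V|\le1$, the first variation formula therefore gives
$$-\int w\chi_j\langle k_j^\perp,V\rangle=\int_{\mathcal D_j}V(w)+O(\varepsilon^{n-1}).$$

The disc is a graph over the complement of an $O(\varepsilon)$-ball in $S(F_j)$. Its height, and $r$ times its gradient, are $O(\delta\eta r^{-1/2}+\varepsilon^{n-1}r^{2-n})$. By (8), $|V(w)|\lesssim\delta\eta$ and $|\nabla V(w)|\lesssim\delta$. So replacing $\mathcal D_j$ by $S(F_j)$ changes the integral by $O(\delta^2\eta)$. Moreover,
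$$\varepsilon^{n-1}\le\varepsilon^4\ll\varepsilon^{29/8}=\delta^2\eta.$$
Consequently,
$$-\int w\chi_j\langle k_j^\perp,V\rangle=dW_{F_j}(V)+O(\delta^2\eta).\tag{12}$$

Normalize the covectors on the left of (12) as in 6.B. Together they form a continuous map of all the parameters, which converges uniformly to $(G_1,\dots,G_J)$. By 6.C and the Brouwer degree, this map has a zero for every small $\varepsilon$, and these zeros can be chosen to converge to the point specified in 6.C.

At such a zero, taking $V=k_j$ shows that $k_j=0$. We have obtained a $w$-minimal immersion $X_\varepsilon:M\to S^N$. It is smooth by elliptic regularity.

**6.F. End of the Proof of 1.A.** It remains to verify the embeddedness conditions in 1.D. By 2.A, 6.C and (11), the $y$-coordinates behave as follows.

(i) On compact subsets of $\Sigma$, the rescaled immersions converge in $C^1$ to $X$, and $y_{ji}/\eta$ converges to a positive multiple of $h_j$.

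(ii) At points $x$ of $\mathcal D_j$ with $r/\varepsilon\to\infty$,
$$y_{ji}/\eta=2\sqrt{|\sigma_{ji}|}\,\langle x,\ell_i\rangle+o(1),\qquad y_{j'i}/\eta=o(1)\quad(j'\neq j).$$
In particular, at such points $y$ determines $j$.

Suppose that $X_\varepsilon$ has double points for a sequence $\varepsilon\to0$, and pass to a subsequence. If $r/\varepsilon\to\infty$, then (ii) puts both preimages in the same $\mathcal D_j$, which is a graph. If $r/\varepsilon$ is bounded, then (i) and the separation of $\Sigma$ force both preimages to converge to the same point of $\Sigma$. This contradicts $C^1$-convergence to an immersion. Thus $X_\varepsilon$ is an embedding for small $\varepsilon$.

The images converge to $S(E)\cup S(E')$. Every point of this set has $e$-part of length $\cos\theta$ and $f$-part of length $\sin\theta$. So nonzero coordinates of both kinds occur at every point of $X_\varepsilon(M)$.

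Finally, suppose that $X_\varepsilon(z')=\iota X_\varepsilon(z)$ along a sequence. Since $\iota p\notin E\cup E'$, both points stay away from $p$. Since $\iota$ fixes $y$, they lie in the same $\mathcal D_j$ by (ii). Their limits then belong to $E_j\cap\iota E_j=\{0\}$, which is impossible.

Lemma 1.D now gives a minimal embedding of $M\times\mathbb T^3$. QED.

## 7. Remaining Problems

**7.A. Fewer Circles.** *Does every closed manifold embed minimally in a round sphere? Does its product with one circle?*

The method above needs a nonconstant weight. Each end of the core pulls on its great sphere through a separating neck. On a closed minimal submanifold of a round sphere, the flux of every Killing field through a separating hypersurface is zero.

The three circles have separate roles. The factors $Q_1,Q_2$ produce the quartic term $u_1^2$, which makes the two nearby spaces $E,E'$ critical. The factor $Q_3$ permits the independent term $u_2^2$, which fixes the amplitudes $Y$ in 6.C and, through them, the position of each sphere.

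**7.B. Low Dimensions.** *Do three circles suffice for $n=3,4$?*

Section 6 requires $\delta\ll\varepsilon$, so that the added coordinates perturb the core only slightly. It also requires $\varepsilon^{n-1}\ll\delta^2\varepsilon$, so that the core barely displaces the spheres. These conditions are compatible only for $n\ge5$.

**7.C. Codimension.** The dimension of our sphere grows with the number of ends of the core. *Can it be bounded in terms of $n$ alone?*
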